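# Gauss Maps and the Codimension of the Mean Curvature Flow

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\Sigma_t$ be an $n$-dimensional ancient mean curvature flow of entropy at most $\Lambda$, for instance a complete minimal submanifold of density $\Lambda$ at infinity. We show that if $\Lambda<2$, then its codimension in its affine span is bounded by a constant independent of $n$. The threshold $2$ is sharp. For general $\Lambda$ the span has dimension at most $(\lfloor\Lambda\rfloor+o(1))n$, and the coefficient is sharp. If the flow is a graph, the codimension is bounded in terms of the slope alone, however large the slope is. The proofs rest on an estimate for the oscillation of the Gauss map along Brownian paths. We also show that the density gaps in the regularity theorems of Allard and White can be taken independent of dimension and codimension.

## 1 Introduction

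Cheng, Li and Yau [6] compared the heat kernel of a minimal submanifold with that of a totally geodesic one. They found that volume controls codimension: a closed minimal submanifold $M^d\subset S^{d+m}$, $m\ge1$, that lies in no equator has volume at least $(1+c_dm)\operatorname{Vol}(S^d)$. Calle [5] and Colding–Minicozzi [8] carried this principle over to the mean curvature flow
$$\frac{d}{dt}F=H,\qquad F:\Sigma^n\times I\to\mathbb R^{n+m}.$$
The role of volume is played by the entropy
$$\lambda(\Sigma_t)=\sup_{x_0,\ r>0}\ (4\pi r)^{-n/2}\int_{\Sigma_t}e^{-|x-x_0|^2/4r},$$
which is nonincreasing by Huisken's monotonicity formula [16]. By [8], an ancient flow of entropy at most $\Lambda$ lies in an affine subspace of dimension at most $C_n\Lambda$. Ancient flows model singularities, so this is a basic reduction in the study of higher codimension.

These estimates depend on the dimension. In contrast, the codimension of an irreducible projective variety in its span is less than its degree, whatever its dimension. We show that the mean curvature flow obeys bounds of the latter kind.

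All flows below are smooth and properly immersed in space-time. An *ancient flow* is one defined for $t<0$. We include among ancient flows the static cones, with vertex removed, over closed immersed minimal submanifolds of the sphere of positive dimension. The entropy of a minimal submanifold is its density at infinity.

**Theorem A.** *Suppose an $n$-dimensional ancient flow has entropy at most $\Lambda$, and let $N$ be the dimension of its affine span.*

*(i) If $\Lambda<2$, then $N\le n+C(\Lambda)$.*

*(ii) For every $\Lambda$ and $\varepsilon>0$, we have $N\le(\lfloor\Lambda\rfloor+\varepsilon)n+C(\Lambda,\varepsilon)$.*

*The constants do not depend on $n$.*

The Lagrangian catenoid of Harvey–Lawson [14] is connected, has entropy $2$, and spans $\mathbb R^{2n}$. So (i) fails for $\Lambda=2$. A union of $\lfloor\Lambda\rfloor$ independent planes shows that the coefficient in (ii) cannot be lowered.

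Another approach to higher codimension restricts the Gauss map $\gamma:\Sigma_t\to G(n,m)$. A simple unit $n$-form $\Omega$ defines a function on $G(n,m)$, and a connected flow with $\Omega\circ\gamma\ge1/\beta$ consists of entire graphs whose volume element, or *slope*, is at most $\beta$. M.-T. Wang [25] proved that $\gamma$ evolves by the harmonic map heat flow, and that $-\ln\Omega$ is convex on a set containing $\{\Omega\ge\frac12\}$. Entire minimal graphs are flat when $\beta<2$ by Jost–Xin [18], and when $\beta\le3$ by Jost–Xin–Yang [19]. Flatness fails for large $\beta$, as shown by the Lawson–Osserman cone [20] and its smoothing by Ding–Yuan [10]. Our second theorem says that, for every $\beta$, the Bernstein property fails in only boundedly many normal directions.

**Theorem B.** *A connected $n$-dimensional ancient flow whose Gauss image lies in $\{\Omega\ge1/\beta\}$ is contained in an affine subspace of dimension at most $n+C(\beta)$.*

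Thus an entire solution of the minimal surface system with slope at most $\beta$ is an affine map plus a map into a subspace of dimension $C(\beta)$. Products of the examples in [10] show that $C(\beta)\to\infty$. They also show that a Lipschitz bound cannot replace the slope bound. Bounds depending on $n$ follow from [8]; see also [9].

When the entropy is close to $1$, the codimension is zero.

**Theorem C.** *There is an absolute constant $\varepsilon_0>0$ such that every self-shrinker, and every minimal cone with smooth link, of entropy less than $1+\varepsilon_0$ is a plane.*

**Corollary A.** *(i) Let $M^d\subset S^{d+m}$ be closed, minimal and contained in no equator, with $\operatorname{Vol}(M)\le\Lambda\operatorname{Vol}(S^d)$. If $\Lambda<2$, then $m\le C(\Lambda)$. If $\Lambda<1+\varepsilon_0$, then $m=0$.*

*(ii) A stationary integral varifold of any dimension and codimension is smooth near every point of density less than $1+\varepsilon_0$.*

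The gaps given by [1] and [6], and the later refinements for arbitrary codimension known to me (see [12]), depend on the dimension. For hypersurfaces, sharp bounds are known for the entropy of closed hypersurfaces [7], [3], [27], and for the density of topologically nontrivial minimizing cones [17]. Round spheres show that $\varepsilon_0\le\sqrt2-1$. We do not determine the best $\varepsilon_0$, and the constants in Theorems A and B are not explicit. For smooth flows, however, Wang's equation gives an explicit global form of White's regularity theorem [26].

**Theorem D.** *Let $\Sigma_t$, $t\in[0,T)$, be a mean curvature flow of any dimension and codimension whose second fundamental form $A$ is bounded on compact time intervals. If $\lambda(\Sigma_0)\le\frac{21}{20}$, then*
$$|A|^2\le\frac{43\,(\lambda(\Sigma_0)-1)}{t}.$$
*In particular, the curvature does not blow up in finite time.*

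In §2 we estimate the Gauss map using the relative entropy of the intrinsic and Euclidean heat kernels. In §3 we show that the flow carries at most $\lfloor\Lambda\rfloor$ independent slowly varying functions. In §4 we show that in a large family of functions of linear growth, most have slowly varying gradients. Theorems A and B follow in §5. Theorem C is proved in §6 and Theorem D in §7.

## 2 The Gauss Map and the Heat Kernel

In §2–§6 the flow is ancient, lies in $\mathbb R^N$, and has entropy at most $\Lambda$. We use the backward time $\tau=-t$ and write $\Sigma_\tau$ for the slice at time $-\tau$. The letters $a,b,c$ in time arguments also denote backward times. Put
$$\Box=\frac{d}{dt}-\Delta=-\frac{d}{d\tau}-\Delta .$$
We identify $\gamma$ with the orthogonal projection onto the tangent plane, and we denote a point and its position vector by the same letter. Matrices carry the Hilbert–Schmidt norm.

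Let $X_\tau$ be the diffusion with generator $\Delta$, run in the direction of increasing $\tau$. For smooth $f$, the process $f(X_\tau,\tau)+\int^\tau\Box f$ is a local martingale. Since $\Box(|x|^2-2n\tau)=0$ and the flow is proper, $X$ does not explode. On a cone, $|X|$ is a Bessel process of dimension $n\ge2$, so $X$ avoids the vertex.

If $u:\mathbb R^N\to\mathbb R^k$ is affine, then $\Box u=0$, and $\nabla u=(Du)\gamma$ is a bounded $k\times N$ matrix. Hence $M_\tau=u(X_\tau)$ is a martingale, with matrix quadratic variation
$$[M]_a^b=2\int_a^b\nabla u\,(\nabla u)^T(X_\tau)\,d\tau. \tag{2.1}$$

For $a<b$, let $K(x,a;y,b)$ be the transition density and let $P_{ab}f(x)=\int_{\Sigma_b}Kf\,dy$. Set
$$\rho(x,a;y,b)=(4\pi(b-a))^{-n/2}e^{-|x-y|^2/4(b-a)}.$$
For an ambient function $f$ we have $\Box f=\partial_tf-\operatorname{tr}(\gamma D^2f)$. In the variables $(x,a)$ this gives
$$\Box\rho=\frac{|(1-\gamma(x))(y-x)|^2}{4(b-a)^2}\,\rho\ge0. \tag{2.2}$$
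Therefore $\rho(x,a;y,b)\ge\int K(x,a;z,c)\rho(z,c;y,b)\,dz$ for $a<c<b$. Letting $c\to b$, we obtain the comparison $K\le\rho$, as in [6].

We work on the interval $1\le\tau\le3$. Define
$$I(x,a)=\int_{\Sigma_3}\Big|\nabla_x\ln\frac K\rho\Big|^2K(x,a;y,3)\,dy,$$
where the integral is over the component containing $x$. Entropies of heat kernels play a similar role for the Ricci flow in Hein–Naber [15] and Bamler [2].

**Theorem 2.1** *For the diffusion started at any $x\in\Sigma_1$,*
$$\mathbf E_x\int_1^3I(X_a,a)\,da+\frac1{16}\,\mathbf E_x\iint_{1<a<c<3}|\gamma(X_a)-\gamma(X_c)|^2\,da\,dc\le\ln\Lambda .$$

*Proof.* Fix $y\in\Sigma_3$ and let $w=K\ln(\rho/K)\ge0$. Since $\Box K=0$,
$$\Box w=K\Big(\Big|\nabla\ln\frac K\rho\Big|^2+\frac{\Box\rho}{\rho}\Big)\ge0.$$
A nonnegative local martingale is a supermartingale, so $w(x,1)\ge\mathbf E_x\int_1^3\Box w(X_a,a)\,da$. We integrate this in $y$. By Jensen's inequality,
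$$\int w(x,1)\,dy\le\ln\int\rho\,dy\le\ln\Lambda.$$
For projections of equal rank, $\operatorname{tr}((1-\gamma)\gamma')=\frac12|\gamma-\gamma'|^2$. So (2.1) and (2.2) give, at any point $z\in\Sigma_a$,
$$\int K\,\frac{\Box\rho}{\rho}\,dy=\frac1{4(3-a)^2}\int_a^3\mathbf E_z|\gamma(z)-\gamma(X_c)|^2\,dc .$$
Since $3-a\le2$, the theorem follows. $\square$

Let $\mu_\tau$ be the measure $(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}d\mathrm{vol}$ on $\Sigma_\tau$, and let $\Theta(\tau)\le\Lambda$ be its mass. We write $\|\cdot\|_\tau$ and $\langle\cdot,\cdot\rangle_\tau$ for the norm and inner product of $L^2(\mu_\tau)$. From now on $\mathbf E$ denotes integration over paths with initial distribution $\mu_1$. This path measure has mass $\Theta(1)$. For a vector-valued function $f$ on space-time, put
$$\mathcal E(f)=\iint_{1<a<c<3}\mathbf E|f(X_a)-f(X_c)|^2\,da\,dc .$$
Theorem 2.1 gives $\mathcal E(\gamma)\le16\Lambda\ln\Lambda$.

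A coordinate function of very small amplitude hardly affects $\gamma$, although it counts toward the codimension. Such functions are detected by $I$, through an inequality of Cramér–Rao type.

**Lemma 2.2** *Let $u:\mathbb R^N\to\mathbb R^k$ be affine. For $x\in\Sigma_a$ put $\Gamma(x,a)=\mathbf E_x[M]_a^3$ and*
$$S(x,a)=\int_a^3\big\langle\nabla u(x),\nabla u(x)-\mathbf E_x\nabla u(X_c)\big\rangle\,dc .$$
*Then*
$$|S|\le2\,I^{1/2}\,\langle\nabla u(\nabla u)^T,\Gamma\rangle^{1/2}, \tag{2.3}$$
$$\int_1^3\mathbf E\,S(X_a,a)\,da=\frac12\mathcal E(\nabla u)+\int_1^3(2-a)\,\mathbf E|\nabla u(X_a)|^2\,da. \tag{2.4}$$

*Proof.* Differentiate the identities $\int K\,dy=1$ and $\int Ku\,dy=u(x)$ in $x$. Interior estimates for $K$ justify differentiation under the integral. We get
$$\nabla u(x)=\int(u(y)-u(x))\otimes\nabla_x\ln K\;K\,dy .$$
Now $\nabla_x\ln\rho=\gamma(x)(y-x)/(2(3-a))$. By (2.1), the covariance of $u(X_3)$ and $X_3$ is $2\int_a^3\mathbf E_x\nabla u(X_c)\,dc$. Hence
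$$\nabla u(x)-\frac1{3-a}\int_a^3\mathbf E_x\nabla u(X_c)\,\gamma(x)\,dc=\int(u(y)-u(x))\otimes\nabla_x\ln\frac K\rho\;K\,dy .$$
Take the inner product with $(3-a)\nabla u(x)$. Since $\Gamma$ is the covariance matrix of $u(X_3)$, Cauchy–Schwarz gives (2.3). Formula (2.4) follows from the identity $2\langle p,p-q\rangle=|p-q|^2+|p|^2-|q|^2$. $\square$

## 3 Slowly Varying Functions

Put $Y=H+x^\perp/2\tau$. Brendle's logarithmic Sobolev inequality [4], after scaling, states that
$$\int\varphi\ln\varphi\,d\mu_\tau-\Big(\int\varphi\,d\mu_\tau\Big)\ln\int\varphi\,d\mu_\tau\le\tau\int\Big(\frac{|\nabla\varphi|^2}{\varphi}+|Y|^2\varphi\Big)d\mu_\tau \tag{3.1}$$
for positive $\varphi$ on a closed submanifold of any codimension. It extends by approximation to $\varphi\ge0$ on an immersed submanifold, when $\sqrt\varphi\in H^1$ has compact support. Indeed, a compact piece can be doubled to a closed immersed submanifold of a larger Euclidean space, and then made embedded by a $C^2$-small perturbation. We combine (3.1) with the argument of Gross [13].

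**Lemma 3.1** *For $a<b$ we have $\mu_aP_{ab}\le\mu_b$, and*
$$\|P_{ab}f\|_a^2+2\int_a^b\|\nabla P_{cb}f\|_c^2\,dc\le\|f\|_b^2, \tag{3.2}$$
$$\|P_{ab}f\|_{L^{p'}(\mu_a)}\le\|f\|_{L^p(\mu_b)}\quad\text{if }p>1\text{ and } p'-1=\frac ba(p-1). \tag{3.3}$$

*Proof.* By exhaustion and approximation, it suffices to consider solutions of $\Box f=0$ on a compact smooth domain with zero boundary values. Huisken's formula (see [11]) reads
$$\frac d{dt}\int\varphi\,d\mu=\int(\Box\varphi-|Y|^2\varphi)\,d\mu$$
for $\varphi=|f|^p$, $p>1$. The choice $p=2$ gives (3.2), and the limit $p\to1$ gives the first assertion.

For (3.3), take $f\ge0$ and let $p-1$ be proportional to $1/\tau$, so that $dp/dt=(p-1)/\tau$. Let $\mathrm{Ent}$ be the left side of (3.1) for $\varphi=f^p$. Then
$$\|f\|_{L^p}^p\frac d{dt}\ln\|f\|_{L^p}=\frac{p-1}{p^2\tau}\mathrm{Ent}-(p-1)\int f^{p-2}|\nabla f|^2d\mu-\frac1p\int|Y|^2f^pd\mu .$$
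This is nonpositive by (3.1), because $(p-1)/p^2\le1/p$. $\square$

Let $\mathcal H$ be the space of functions on the space-time slab $1\le\tau\le3$ with norm $\|f\|^2=\int_1^3\|f\|_\tau^2\,d\tau$. Define
$$D_{ab}(f)=\|f\|_a^2+\|f\|_b^2-2\langle f,P_{ab}f\rangle_a,\qquad\mathcal D(f)=\iint_{1<a<b<3}D_{ab}(f)\,da\,db .$$
Since $P_{ab}$ is a contraction, $D_{ab}(f)\ge(\|f\|_a-\|f\|_b)^2$. Thus $\mathcal D$ is a bounded nonnegative quadratic form. For vector-valued functions we sum over components.

Let $\nu_\tau=\mu_1P_{1\tau}\le\mu_\tau$ be the distribution of $X_\tau$. Since $(\mu_a-\nu_a)P_{ab}\le\mu_b-\nu_b$, we have
$$\mathcal D(f)\le\mathcal E(f)+4\int_1^3\!\!\int|f|^2\,d(\mu_\tau-\nu_\tau)\,d\tau. \tag{3.4}$$
Let $\mathcal S_\alpha\subset\mathcal H$ be the spectral subspace of $\mathcal D$ for the interval $[0,\alpha]$, and let $\Pi$ be the projection onto it. Then $\|f-\Pi f\|^2\le\mathcal D(f)/\alpha$.

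**Proposition 3.2** *(i) There is $\alpha=\alpha(\Lambda)>0$ such that $\dim\mathcal S_\alpha\le\lfloor\Lambda\rfloor$.*

*(ii) There is $\alpha=\alpha(\beta)>0$ such that $\dim\mathcal S_\alpha\le1$ for flows of entire graphs with slope at most $\beta$ and $\Theta(1)\ge\frac12$.*

*Proof.* Let $\ell=\lfloor\Lambda\rfloor+1$ in case (i), and $\ell=2$ in case (ii). Suppose $f_1,\dots,f_\ell\in\mathcal S_\alpha$ are orthonormal. Below, $o(1)$ tends to zero with $\alpha$, uniformly in the flow.

Put $d(a,b)=d(b,a)=\sum_iD_{ab}(f_i)$. Choose $a\in[1,\frac32]$ and $b\in[\frac52,3]$ with
$$d(a,b)+\int_1^3d(a,c)\,dc=o(1).$$
For every unit vector $f$ in the span of the $f_i$, the quantities $\|f\|_a^2$, $\|f\|_b^2$ and $\langle f,P_{ab}f\rangle_a$ are then all $\frac12+o(1)$. Hence
$$\|P_{ab}\psi\|_a\ge(1-o(1))\|\psi\|_b \tag{3.5}$$
on an $\ell$-dimensional subspace of $L^2(\mu_b)$.

(i) By (3.5), the spectral subspace of $T=P_{ab}^*P_{ab}$ for an interval $[1-o(1),1]$ contains orthonormal functions $\psi_1,\dots,\psi_\ell$. The adjoint $P_{ab}^*$ is a contraction on every $L^p$. So by (3.3), $T^j$ is a contraction from $L^2$ to $L^p$, where $p=1+(b/a)^j$. For fixed $j$ and every unit vector $\xi\in\mathbb R^\ell$, it follows that
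$$\int|\xi\cdot\psi|^p\,d\mu_b\le1+o(1),\qquad\psi=(\psi_1,\dots,\psi_\ell).$$
Let $m_p$ be the average of $|\xi_1|^p$ over $S^{\ell-1}$. Averaging in $\xi$ and using Hölder's inequality, we find
$$\ell=\int|\psi|^2d\mu_b\le\Lambda\,m_p^{-2/p}(1+o(1)).$$
Since $m_p^{1/p}\to1$ as $p\to\infty$ and $\ell>\Lambda$, this is impossible if $j$ is large and $\alpha$ is then small.

(ii) Choose $\psi$ satisfying (3.5) with $\|\psi\|_b=1$ and $\int P_{ab}\psi\,d\mu_a=0$. By (3.2) there is $c\in[a,2]$ for which $h=P_{cb}\psi$ satisfies $\|\nabla h\|_c=o(1)$. By (3.3), $h$ is bounded in $L^{9/4}(\mu_c)$. We claim that $h$ is within $o(1)$ of a constant in $L^2(\mu_c)$. Then the same is true of $P_{ab}\psi=P_{ac}h$. This is a contradiction, because $P_{ab}\psi$ has mean zero and norm $1-o(1)$.

To prove the claim, write $\Sigma_c$ as the graph of a map $w$ with slope $v\le\beta$. Let $\sigma$ be the Gaussian probability measure on $\mathbb R^n$ with variance $2c$ in each direction. Then
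$$\mu_c=ve^{-|w|^2/4c}\sigma,\qquad|Dw|\le\beta,\qquad|Dh|\le\beta|\nabla h|.$$
The Gaussian Poincaré inequality bounds the variance of $w$ by $2c\beta^2$. Since $\Theta(c)\ge\frac12$, the mean of $w$ is bounded too. Thus $\int|w|^2d\sigma\le C(\beta)$.

Let $h_R$ be $h$ truncated at $\pm R$, and let $\chi=(1-|w|/R^2)_+$. Then
$$\int|D(\chi h_R)|^2d\sigma\le C(\beta,R)\|\nabla h\|_c^2+\frac{C(\beta)}{R^2},\qquad\int(1-\chi)^2h_R^2\,d\sigma\le\frac{C(\beta)}{R^2}.$$
Apply the Gaussian Poincaré inequality to $\chi h_R$, and use $\mu_c\le\beta\sigma$ and $\|h-h_R\|_c\le C(\beta)R^{-1/8}$. Taking $R$ large and then $\alpha$ small proves the claim. $\square$

Write $\bar f$ for the mean of $f$ with respect to $d\mu_\tau\,d\tau$.

**Corollary 3.3** *Suppose $\dim\mathcal S_\alpha\le1$, $\Theta(1)\ge\frac12$ and $n(\Theta(3)-\Theta(1))\le\delta\le\alpha/32$. Then*
$$\|f-\bar f\|^2\le C\Big(\mathcal D(f)+\frac\delta n\|f\|^2\Big),\qquad\|\gamma-\bar\gamma\|^2\le C(\ln\Lambda+\delta), \tag{3.6}$$
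*where $C$ depends only on $\alpha$ and an upper bound for $\Lambda$.*

*Proof.* By (3.4), $\|1-\Pi1\|^2\le8\delta/(n\alpha)\le\frac14$, while $\|1\|\ge1$. So $\Pi1$ spans $\mathcal S_\alpha$, and $\Pi f$ is within $C\sqrt{\delta/n}\,\|f\|$ of a constant. This proves the first inequality. The second follows from (3.4) and Theorem 2.1, since $|\gamma|^2=n$. $\square$

## 4 Functions of Linear Growth

On a plane through the origin, linear functions satisfy $\|u\|_3^2=3\|u\|_1^2$. We say that a space $U$ of affine functions has *growth $\delta$* if
$$0<\|u\|_3^2\le3(1+\delta)\|u\|_1^2\quad\text{for all }u\in U\setminus\{0\}.$$

**Proposition 4.1** *Consider a sequence of flows of entropy at most $\Lambda$, of arbitrary dimensions. Suppose they carry spaces $U$ of growth $\delta\to0$ and dimension $k\to\infty$. Let $u=k^{-1/2}(u_1,\dots,u_k)$, where the $u_j$ form a basis of $U$ orthonormal for $\langle\cdot,\cdot\rangle_1$, and let $M_\tau=u(X_\tau)$. Then*
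$$\mathbf E|M_\tau|^2\to\tau\ \text{ for }1\le\tau\le3,\qquad\|\nabla u\|\to1,\qquad\mathcal D(\nabla u)\to0.$$

*Proof.* **Step 1.** Fix $1\le a<b\le3$ and put $q=\sqrt{a/b}$. We show that
$$\mathbf E\big(M_a\cdot M_b-q|M_a||M_b|\big)_+\to0. \tag{4.1}$$
The idea is that a map which is spread over many dimensions cannot be more stable under noise than a linear map. It resembles the lower bound for locality-sensitive hashing in [23].

Let $p=1+q$. By (3.3) and Hölder's inequality, every $f\ge0$ satisfies
$$\mathbf E f(X_a)f(X_b)\le\|f\|_{L^p(\mu_a)}\|f\|_{L^p(\mu_b)}.$$
Apply this to $f=|u|\exp(\theta\,\xi\cdot u/|u|)$, where $\theta>0$ is fixed, and average over a standard Gaussian vector $\xi\in\mathbb R^k$. Let $\zeta(x,y)$ be the cosine of the angle between $u(x)$ and $u(y)$. The average of the left side is
$$e^{\theta^2}\,\mathbf E\,|M_a||M_b|e^{\theta^2\zeta(X_a,X_b)}.$$
The average of $\|f\|^{2p}_{L^p(\mu_\tau)}$ is $e^{p^2\theta^2}B_\tau$, where
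$$B_\tau=\iint|u(x)|^p|u(y)|^pe^{p^2\theta^2\zeta(x,y)}\,d\mu_\tau\,d\mu_\tau .$$
Hölder's inequality in $\xi$ therefore gives
$$\mathbf E\,|M_a||M_b|e^{\theta^2(\zeta(X_a,X_b)-q)}\le(B_aB_b)^{1/2p}. \tag{4.2}$$

For $\delta\le\frac13$, the Gram matrix of the components of $u$ in $L^2(\mu_\tau)$ has eigenvalues at most $4/k$. Hence
$$\iint(u(x)\cdot u(y))^2\,d\mu_\tau\,d\mu_\tau\le16/k.$$
Since $|e^{p^2\theta^2\zeta}-1|\le C(\theta)|\zeta|$ and $p\le2$, Cauchy–Schwarz gives $B_\tau=(\int|u|^pd\mu_\tau)^2+o(1)$. So the right side of (4.2) is at most $C(\Lambda)+o(1)$. The upper limit of the quantity in (4.1) is then at most $C(\Lambda)/\theta^2$. Since $\theta$ is arbitrary, (4.1) follows.

**Step 2.** Put $R_\tau=|M_\tau|/\sqrt\tau$ and $r_\tau^2=\mathbf ER_\tau^2\ge\frac13$. The martingale property and (4.1) give
$$r_a^2=\frac1a\mathbf E\,M_a\cdot M_b\le\mathbf ER_aR_b+o(1)\le r_ar_b+o(1).$$
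Since $r_1=1$ and $r_3^2\le1+\delta$, we conclude that $r_\tau\to1$ for every $\tau$. This is the first assertion.

Both inequalities in the last display are thus asymptotically equalities. In particular, $R_a-R_b\to0$ in $L^2$. Together with (4.1), this yields
$$M_a\cdot M_b-aR^2\to0\ \text{ in }L^1\quad(a\le b), \tag{4.3}$$
where $R=|M_1|$. Moreover $R$ is bounded in $L^4$, by (3.3) and the inequality $|u|\le P_{13}|u|$.

**Step 3.** Write $[M]=[M]_1^3$. We show that
$$\mathbf E\,|[M]|\to0,\qquad\operatorname{tr}[M]-2R^2\to0\ \text{ in }L^1. \tag{4.4}$$
Divide $[1,3]$ into $J$ equal intervals $[a_j,a_{j+1}]$, and let $d_j$ be the corresponding increments of $M$. By (4.3), $d_i\cdot d_j-\frac2J\delta_{ij}R^2\to0$ in $L^1$. Hence
$$\mathbf E\Big|\sum_jd_j\otimes d_j\Big|\to\frac2{\sqrt J},\qquad\sum_j|d_j|^2-2R^2\to0\ \text{ in }L^1.$$
Put $Z_\tau=M_\tau-M_{a_j}$ on $(a_j,a_{j+1}]$. By Itô's formula,
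$$\sum_jd_j\otimes d_j-[M]=L,\qquad L=\int_1^3(Z\otimes dM+dM\otimes Z).$$
Apply Doob's inequality on each interval to the submartingale $(|Z|-R\sqrt{2/J})_+$. This gives $\mathbf E\sup|Z|^2\le2/J+o(1)$. The Burkholder–Davis–Gundy inequality for Hilbert space valued martingales has constants independent of the dimension. Therefore
$$\mathbf E|L|+\mathbf E|\operatorname{tr}L|\le C\,\mathbf E\big(\sup|Z|\,(\operatorname{tr}[M])^{1/2}\big)\le CJ^{-1/2}+o(1).$$
Letting $J\to\infty$ proves (4.4).

**Step 4.** We now apply Lemma 2.2. Fix $\eta>0$. Where $|\Gamma|\le\eta$, inequality (2.3) gives $|S|\le2\sqrt\eta\,I^{1/2}|\nabla u|$. By Theorem 2.1, this region contributes at most $C(\Lambda)\sqrt\eta$ to $\int_1^3\mathbf E|S|\,da$.

Let $\mathcal F_a$ be the filtration of $X$, and let $\mathcal B$ be the event
$$\sup_a\mathbf E\big(|[M]|\ \big|\ \mathcal F_a\big)>\eta .$$
Its measure tends to zero, by (4.4) and Doob's inequality. Outside $\mathcal B$ we have $|\Gamma(X_a,a)|\le\eta$. By the definition of $S$ and Cauchy–Schwarz, the region $|\Gamma|>\eta$ contributes at most
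$$C\Big(\mathbf E\int_1^3\mathbf 1_{\{|\Gamma|>\eta\}}|\nabla u|^2(X_a)\,da\Big)^{1/2}\le C\big(\mathbf E\,\mathbf 1_{\mathcal B}\operatorname{tr}[M]\big)^{1/2}.$$
This tends to zero by (4.4) and the $L^4$ bound on $R$. Hence the left side of (2.4) tends to zero.

The last integral in (2.4) also tends to zero, because for every $\tau$
$$2\int_1^\tau\mathbf E|\nabla u(X_a)|^2da=\mathbf E|M_\tau|^2-1\to\tau-1. \tag{4.5}$$
Thus $\mathcal E(\nabla u)\to0$. Finally, (3.2) gives $2\|\nabla u\|^2\le\|u\|_3^2-1\le2+o(1)$. Comparing with (4.5) at $\tau=3$, we see that $\|\nabla u\|\to1$ and that the last term of (3.4) tends to zero for $f=\nabla u$. So $\mathcal D(\nabla u)\to0$. $\square$

## 5 Codimension Bounds

We may assume that the flow spans $\mathbb R^N$. Let $V$ be the space of affine functions, so $\dim V=N+1$. For $U\subset V$, call the eigenvalues of the form $\|\cdot\|_3^2$ relative to $3\|\cdot\|_1^2$ on $U$ the *ratios* of $U$. Denote their product by $\kappa(U)$. By (3.2), every ratio is at least $\frac13$.

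We first choose a good scale, using the determinant argument of P. Li [22]; compare [8].

**Lemma 5.1** *Let $\delta>0$. After a parabolic rescaling about the origin, $\|\cdot\|_1$ is a norm on $V$, and*
$$\kappa(V)\le2,\qquad\Theta(1)\ge\tfrac12,\qquad n(\Theta(3)-\Theta(1))\le\delta, \tag{5.1}$$
$$\|e\cdot x\|_\tau^2\le2\tau\Big(1+\frac1n\Big)\Theta(1)|e|^2\quad\text{for }\tau=1,3\text{ and }e\in\mathbb R^N. \tag{5.2}$$

*Proof.* As $\tau\to\infty$, the mass $\Theta(\tau)$ increases to a limit $\Theta_\infty$. By the entropy bound, this limit does not depend on the center of the Gaussian. Centering at a point of the flow shows that $\Theta_\infty\ge1$.

The entropy bound also gives $\int|x|^4d\mu_b\le C(n)\Lambda b^2$. Split $\mu_b$ into $\mu_aP_{ab}$ and a remainder of mass at most $\Theta_\infty-\Theta(a)$. For $|e|=1$, we obtain from (2.1)
$$\|e\cdot x\|_b^2\le\|e\cdot x\|_a^2+2\Theta_\infty b+C(n,\Lambda)\,b\,(\Theta_\infty-\Theta(a))^{1/2}.$$
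Letting $b\to\infty$ and then $a\to\infty$ gives $\limsup_{b\to\infty}\|e\cdot x\|_b^2/b\le2\Theta_\infty$, uniformly in $e$.

The forms $\|\cdot\|_\tau^2$ on $V$ are nondecreasing, and they are eventually definite because the flow spans $\mathbb R^N$. So everything except $\kappa(V)\le2$ holds at all large scales. In a fixed basis these forms have determinant $O(\tau^{N+1})$. Hence $\kappa(V)\le2$ holds at infinitely many of the scales $\tau=3^j$. $\square$

We prove the general bound first.

**Theorem A (ii).** *If the entropy is at most $\Lambda$, then $N\le(\lfloor\Lambda\rfloor+\varepsilon)n+C(\Lambda,\varepsilon)$.*

*Proof.* Fix $\varepsilon\in(0,\frac12)$ and take $\alpha$ from Proposition 3.2(i). By Proposition 4.1 there are $\delta>0$ and $k_0$, depending only on $\Lambda$ and $\varepsilon$, with the following property. On every space of growth $\delta$ and dimension at least $k_0$, the form
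$$u\mapsto\mathcal D(\nabla u)-\varepsilon\alpha\|\nabla u\|^2$$
has negative trace. Hence every space $U$ of growth $\delta$ has a subspace $U'$ of codimension at most $k_0$ on which this form is negative definite.

Choose a basis $u_j$ of $U'$ whose gradients are orthonormal with respect to $\|\cdot\|$. Then $\|\Pi\nabla u_j\|^2\ge1-\varepsilon$. Let $\psi_i$ and $e_l$ be orthonormal bases of $\mathcal S_\alpha$ and $\mathbb R^N$. The gradients are tangent, so Bessel's inequality gives
$$(1-\varepsilon)\dim U'\le\sum_{i,l,j}\langle\nabla u_j,\psi_i\gamma e_l\rangle^2\le\sum_{i,l}\|\psi_i\gamma e_l\|^2=n\dim\mathcal S_\alpha .$$
Thus, after rescaling as in Lemma 5.1, the number of ratios of $V$ not exceeding $1+\delta$ is at most
$$N_1=\frac{\lfloor\Lambda\rfloor n}{1-\varepsilon}+k_0.$$
By the first assertion of Proposition 4.1, at most $k_1(\Lambda,\varepsilon)$ ratios are below $(1+\delta)^{-\varepsilon}$. Therefore
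$$2\ge\kappa(V)\ge3^{-k_1}(1+\delta)^{N+1-N_1-\varepsilon N_1}.$$
This gives $N\le(1+\varepsilon)N_1+C(\Lambda,\varepsilon)$. Since $\varepsilon$ is arbitrary, the result follows. $\square$

Under the hypothesis of Theorem B, each slice is complete, and its projection to the plane dual to $\Omega$ shortens tangent vectors by at most a factor $\beta$. The projection is therefore a covering, and the slice is an entire graph of slope at most $\beta$. Its entropy is at most $\beta$. So the next statement contains both Theorem A (i) and Theorem B.

**Theorem 5.2** *Suppose that $\Lambda<2$, or that the flow consists of entire graphs of slope at most $\beta=\Lambda$. Then $N\le n+C(\Lambda)$.*

*Proof.* In this proof $C$ depends only on $\Lambda$. Rescale as in Lemma 5.1, with a small $\delta$ to be chosen. By Proposition 3.2, Corollary 3.3 applies. Averaging over the values of the Gauss map, we find a projection $\gamma_0$ of rank $n$ with
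$$\|\gamma-\gamma_0\|^2\le2\|\gamma-\bar\gamma\|^2\le C. \tag{5.3}$$
Let $V_0=\{e\cdot x:\gamma_0e=e\}$, and let $V_1$ be its orthogonal complement in $V$ for $\langle\cdot,\cdot\rangle_3$. Fischer's determinant inequality, applied to $\|\cdot\|_1^2$, gives
$$\kappa(V_0)\kappa(V_1)\le\kappa(V)\le2. \tag{5.4}$$

We first bound $\kappa(V_0)$ from below. For $e$ in the range of $\gamma_0$,
$$\|e\cdot x\|_3^2\ge\|e\cdot x\|_1^2+2\int_1^3\mathbf E|\gamma(X_a)e|^2da=\|e\cdot x\|_1^2+4\Theta(1)\,Be\cdot e .$$
This defines a symmetric operator $0\le B\le1$ on the range of $\gamma_0$, and $\operatorname{tr}(1-B)\le C$ by (5.3). Using (5.2) and the inequality $1+2s\ge3^s$ on $[0,1]$, we get
$$\kappa(V_0)\ge\Big(1+\frac1n\Big)^{-n}\det\frac{1+2B}3\ge3^{-1-\operatorname{tr}(1-B)}\ge\frac1C. \tag{5.5}$$

We claim that there are $\delta>0$ and $k_0$, depending only on $\Lambda$, such that $V_1$ has at most $k_0$ ratios not exceeding $1+\delta$. Given the claim, (5.4) and (5.5) yield
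$$3^{-k_0}(1+\delta)^{N+1-n-k_0}\le C,$$
which proves the theorem.

If the claim fails, there is a sequence as in Proposition 4.1 with $U\subset V_1$, for which (5.1) holds with $\delta\to0$. Let $Q$ be the mean of $\nabla u$, a constant $k\times N$ matrix. By (3.6), $\|\nabla u-Q\|\to0$. For every unit vector $\xi\in\mathbb R^k$, (3.2) gives
$$|Q^T\xi|^2\le\|\nabla(\xi\cdot u)\|^2\le2/k.$$
So the operator norm of $Q$ tends to zero. By (5.3) and the identity $(\nabla u)\gamma=\nabla u$,
$$\|Q\gamma_0-\nabla u\|\le\|Q(\gamma_0-\gamma)\|+\|(Q-\nabla u)\gamma\|\to0.$$

Put $z=Q\gamma_0x$. Then $\|\nabla z-\nabla u\|\to0$, and $2\Theta(1)|Q\gamma_0|^2\le1+o(1)$. By (5.2), $\|z\|_1^2\le2+o(1)$ and $\|z\|_3$ is bounded. Hence, by (2.1) and (4.5),
$$\int u\cdot z\,d\nu_3=\langle u,z\rangle_1+2\int_1^3\mathbf E\langle\nabla u,\nabla z\rangle(X_a)\,da\ge2-\sqrt2-o(1).$$
Also
$$\int|u|^2d(\mu_3-\nu_3)=\|u\|_3^2-\mathbf E|M_3|^2\to0.$$
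Thus $\langle u,z\rangle_3>0$ far along the sequence. But the components of $u$ lie in $V_1$ and those of $z$ lie in $V_0$, so $\langle u,z\rangle_3=0$. This contradiction proves the claim. $\square$

## 6 The Density Gap

When the entropy is close to $1$, the smallness of $I$ takes the place of the large dimension $k$.

**Theorem C.** *There is an absolute constant $\varepsilon_0>0$ such that every self-shrinker, and every minimal cone with smooth link, of entropy less than $1+\varepsilon_0$ is a plane.*

*Proof.* Let $\Lambda\le\frac32$ be the entropy, and suppose the associated self-similar flow spans $\mathbb R^N$. Here $\Theta$ is constant, so $\nu_\tau=\mu_\tau$ and $\mathcal D=\mathcal E$. Corollary 3.3 applies with $\delta=0$ and $\alpha=\alpha(\frac32)$. All constants below are therefore absolute.

Let $p_1,\dots,p_N\in[0,1]$ be the eigenvalues of $\bar\gamma$. Since $\gamma^2=\gamma$, (3.6) gives
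$$\sum_jp_j=n,\qquad\sum_jp_j(1-p_j)\le C\ln\Lambda. \tag{6.1}$$
Let $e$ be an eigenvector for $p_j$, scaled so that $u=e\cdot x$ has $\|u\|_1=1$. By self-similarity, $\|u\|_\tau^2=\tau$ and $\mathbf E|\nabla u(X_a)|^2=\frac12$. So the last integral in (2.4) vanishes. Self-similarity and (3.3) also give
$$\mathbf EM_3^4=9\int u^4d\mu_1\le9\|u\|_3^4=81.$$
By the Burkholder–Davis–Gundy inequality,
$$\mathbf E\int_1^3|\nabla u|^2\,\Gamma(X_a,a)\,da=\frac14\mathbf E\big([M]_1^3\big)^2\le C .$$
Lemma 2.2 and Theorem 2.1 now give $\mathcal D(\nabla u)\le C\sqrt{\ln\Lambda}$. Since $\nabla u=\gamma e$ has norm $1$ and mean $p_je$, (3.6) yields
$$1-p_j=\|\nabla u-\overline{\nabla u}\|^2\le C\sqrt{\ln\Lambda}.$$
If $\Lambda$ is close to $1$, then every $p_j\ge\frac12$. By (6.1),
$$N-n=\sum_j(1-p_j)\le C\ln\Lambda<1.$$
Thus $N=n$, and the multiplicity is one because $\Lambda<2$. $\square$

*Proof of Corollary A.* For (i), apply Theorems A and C to the cone over $M$.

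For (ii), take $\varepsilon_0\le\frac12$. By Allard's theorem [1], it suffices to show that a stationary integral $n$-cone of density less than $1+\varepsilon_0$ is a plane of multiplicity one. We use induction on $n$. For $n=1$ the density is a multiple of $\frac12$, so the cone is a line. For $n\ge2$, a tangent cone at any point other than the vertex splits off a line and has density less than $1+\varepsilon_0$. By induction it is a plane. Allard's theorem then shows that the link is smooth with multiplicity one, and Theorem C applies. $\square$

## 7 Curvature Estimates

We return to a flow on $[0,T)$ as in Theorem D. Fix a point $(x_0,t_0)$ of the flow, translate so that $x_0=0$, and put $\tau=t_0-t$. Define $\mu_\tau$ and $\Theta(\tau)$ as before. Then $\Theta(0+)\ge1$ and $\Theta(\tau)\le\lambda(\Sigma_0)$. The curvature and its derivatives are bounded at positive times, and the volume growth is Euclidean. This justifies the integrations by parts below.

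**Lemma 7.1** *Suppose $|A|^2\le\kappa$ for $t_0-\tau_0\le t\le t_0$, where $\tau_0<t_0$ and $\kappa\tau_0\le\frac14$. Then*
$$\Theta(\tau_0)\ge1+\frac4{17}\,\tau_0\,|A|^2(x_0,t_0).$$

*Proof.* Give $G(n,m)$ the metric for which $d\gamma=A$, and put $A^2_{ij}=\langle A_{ik},A_{jk}\rangle$. Let $\mathcal K$ be the term containing the curvature of $G(n,m)$ in the Bochner formula for $\gamma$. The Gauss equation gives $\mathrm{Ric}=\langle H,A\rangle-A^2$, and $\frac d{dt}g=-2\langle H,A\rangle$. Since $\gamma$ is a harmonic map heat flow [25],
$$\Box|A|^2=-2|\nabla A|^2+2\mathcal R,\qquad\mathcal R=\mathcal K+|A^2|^2.$$
This is the usual evolution equation of $|A|^2$, and $\mathcal R\le\frac32|A|^4$ by Li–Li [21].

Let $W=2\tau H+x^\perp$ and $f=|x|^2/4\tau$. The equations for $H$ and $x^\perp$ (see [24]) give
$$\Box|W|^2=-2|\nabla W|^2+2|\langle W,A\rangle|^2.$$
By the Codazzi equation,
$$\nabla W=2\tau\big(\operatorname{tr}\nabla d\gamma-d\gamma(\nabla f)\big),$$
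which is $2\tau$ times the tension field of $\gamma$ for the weight $e^{-f}$. Moreover
$$\mathrm{Ric}+\nabla^2f=\frac{g+\langle W,A\rangle}{2\tau}-A^2 .$$
The weighted Bochner formula therefore integrates to
$$\int|\nabla W|^2d\mu=4\tau^2\int(|\nabla A|^2-\mathcal R)\,d\mu+2\tau\int\big(|A|^2+\langle W,A_{ij}\rangle A^2_{ij}\big)d\mu. \tag{7.1}$$

Put $h(\tau)=\int|A|^2d\mu_\tau$, $w(\tau)=\int|W|^2d\mu_\tau$ and $h_0=|A|^2(x_0,t_0)$. Huisken's formula gives $\Theta'=w/4\tau^2$ and $h'\ge-3\kappa h$. Hence $h\ge h_0e^{-3\kappa\tau}$. The same formula and (7.1) give
$$w'\ge4\tau(1-3\kappa\tau)h-4\kappa\tau\sqrt{wh}-2\kappa w\ge4\tau\Big(1-\frac72\kappa\tau\Big)h-4\kappa w .$$
So $(e^{4\kappa\tau}w)'\ge4h_0\tau(1-\frac72\kappa\tau)$ for $\tau\le\tau_0$. Integrating from $0$, we find
$$\Theta'(\tau)\ge\frac{h_0}2e^{-4\kappa\tau}\Big(1-\frac73\kappa\tau\Big).$$
The function $e^{-4s}(1-\frac73s)$ is decreasing on $[0,\frac14]$, and its average there exceeds $0.477>\frac8{17}$. The lemma follows. $\square$

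**Theorem D.** *If $\lambda(\Sigma_0)\le\frac{21}{20}$, then $|A|^2\le43(\lambda(\Sigma_0)-1)/t$.*

*Proof.* Fix $T'<T$ and let $Q$ be the supremum of $t|A|^2$ for $t\le T'$. We may assume $Q>0$. At any point with $0<t_0\le T'$, Lemma 7.1 applies with
$$\kappa=\frac{10Q}{9t_0},\qquad\tau_0=t_0\min\Big\{\frac1{10},\frac9{40Q}\Big\}.$$
Taking the supremum over such points gives
$$\lambda(\Sigma_0)-1\ge\frac4{17}\min\Big\{\frac Q{10},\frac9{40}\Big\}.$$
Since $\frac4{17}\cdot\frac9{40}>\frac1{20}$, the minimum equals $Q/10$. Hence $Q\le43(\lambda(\Sigma_0)-1)$. $\square$
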